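\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{A counterexample to Erd\H{o}s's conjecture on $C_4$-free subgraphs of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s conjectured that a subgraph of the hypercube $Q_n$ with no
four-cycle has at most $(\frac12+o(1))\,n2^{n-1}$ edges. We disprove this
conjecture: there is an explicit constant $\varepsilon>0$ such that
$\ex(Q_n,C_4)\ge(\frac12+\varepsilon)\,n2^{n-1}$ for every $n$.
We first construct $C_4$-free subgraphs of density
$\frac12+\Omega((\log n)^{-3/2})$, improving the previous lower bound
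$\frac12+\Omega(n^{-1/2})$. We then show that a large enough excess over
$\frac12$ in one dimension gives a constant excess in all dimensions.
The proofs are elementary and use no computer calculation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ex(Q_n,C_4)$ be the largest number of edges in a $C_4$-free subgraph
of the $n$-dimensional hypercube, and put
\[
 \rho_n=\frac{\ex(Q_n,C_4)}{n2^{n-1}},\qquad
 \pi_\square(C_4)=\lim_{n\to\infty}\rho_n .
\]
The limit exists because averaging over faces shows that $\rho_n$ is
nonincreasing. Taking every second layer of edges gives $\rho_n\ge\frac12$.
Erd\H{o}s \cite[Problem~10]{Erdos} conjectured that
$\pi_\square(C_4)=\frac12$.

\subsection*{Previous results}
Upper bounds on $\pi_\square(C_4)$ were obtained by Chung \cite{Chung}
(about $0.623$), Thomason and Wagner \cite{TW} ($0.62256$), Balogh, Hu,
Lidick\'y and Liu \cite{BHLL} ($0.6068$), and Baber \cite{Baber}
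($0.60318$). The best one is due to Zhou, Ma, Yang, Ren, Yang and Li
\cite{Zhou}, who also proved $\ex(Q_7,C_4)=304$ and $\ex(Q_8,C_4)\le683$.
After their work the known range was
\[
 \tfrac12\le\pi_\square(C_4)<0.59088405 .
\]

The lower bound $\frac12$ had been improved only by terms that tend to zero.
Brass, Harborth and Nienborg \cite{BHN} proved
$\rho_n\ge\frac12+\frac1{2\sqrt n}$ when $n$ is a power of four, and Wang
\cite{Wang} recently proved $\rho_n\ge\frac12+\frac1{2\sqrt n}-O(n^{-3/2})$
for all $n$. In these constructions the complement in $Q_n$ is also
$C_4$-free. Bialostocki \cite{Bial} showed that such a graph has density at
most $\frac12+\frac1{2\sqrt n}$.

\subsection*{New results}
We show that Erd\H{o}s's conjecture is false.

\begin{theorem}\label{thm:main}
For every $n\ge1$,
\[
 \ex(Q_n,C_4)\ge\Bigl(\frac12+10^{-30000}\Bigr)n2^{n-1}.
\]
In particular, $\pi_\square(C_4)>\frac12$.
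\end{theorem}

This raises the lower end of the range above. The upper end remains that of
\cite{Zhou}, and we have not tried to optimize the constant.
Theorem~\ref{thm:main} follows from two independent results.

\begin{theorem}\label{thm:log}
For every $n\ge2$,
\[
 \rho_n\ge\frac12+\frac1{16\lceil\log_2 n\rceil^{3/2}} .
\]
\end{theorem}

This bound exceeds $\frac12+\frac1{2\sqrt n}$ for all $n\ge2^{19}$. So in
these dimensions no extremal graph has a $C_4$-free complement. By contrast,
the extremal value $304$ in dimension seven is attained by such a graph
(see \cite{Zhou}).

\begin{theorem}\label{thm:transfer}
Let $T\ge16$ be an even integer, let $M=T^7$, and suppose that
\[
 \delta:=\rho_M-\frac12-\frac3T>0 .
\]
Then $\rho_n\ge\frac12+\frac19\delta^2e^{-T}$ for every $n\ge1$.
\end{theorem}

Theorem~\ref{thm:transfer} needs an excess of more than $3M^{-1/7}$ in
dimension $M$. The earlier constructions give only order $M^{-1/2}$, but
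Theorem~\ref{thm:log} gives enough.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $T=2^{16}$, so that $M=2^{112}$. Since $\sqrt{112}<10.6$, we have
$16\cdot112^{3/2}<19000$. By Theorem~\ref{thm:log},
\[
 \delta>\frac1{19000}-\frac3{65536}>6\cdot10^{-6}.
\]
Also $e^{-65536}>10^{-29000}$, because $\log_{10}e<0.44$. Hence
$\frac19\delta^2e^{-T}>10^{-30000}$, and Theorem~\ref{thm:transfer}
completes the proof.
\end{proof}

\subsection*{Sources of ideas}
The proofs below are self-contained. Classifying an edge by the numbers of
ones before and after its direction is a familiar device; see \cite{Chung}
and Alon, Radoi\v{c}i\'c, Sudakov and Vondr\'ak \cite{ARSV}.
Section~\ref{sec:log} uses a multiscale version of it. The use of rare large
jumps there was suggested by the failure of Korn's inequality in $L^1$,
which goes back to Ornstein \cite{Ornstein}. Section~\ref{sec:transfer}
places a random structure on a bounded number of consecutive layers. This
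was inspired by the counterexamples of Ellis, Ivan and Leader \cite{EIL} to
the daisy conjecture and of Tompkins \cite{Tompkins} to the diamond
conjecture. We use random subcubes in place of linear algebra.

\subsection*{Notation}
The vertices of $Q_n$ are the subsets of $[n]=\{1,\dots,n\}$. For
$i\notin A$ write $A+i=A\cup\{i\}$. An edge is written $(A,A+i)$, with the
smaller set first. Every four-cycle of $Q_n$ is a \emph{square}, with
vertices $A$, $A+i$, $A+j$, $A+i+j$. Both proofs construct a random subgraph
that never contains a square and that contains each edge with at least the
stated probability. Linearity of expectation then gives the bound on
$\rho_n$.

\section{Proof of Theorem~\ref{thm:log}}\label{sec:log}

\subsection{The construction}
Let $d=\lceil\log_2n\rceil$ and $R=4d$. Give the elements of $[n]$ distinct
names in $\{0,1\}^d$. Let $P(i)$ be the set of the $d$ nonempty prefixes of
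the name of $i$. For a binary word $u$ of length between $1$ and $d$, put
\[
 I_u=\{i\in[n]:u\in P(i)\}.
\]
Let $\bar u$ be $u$ with its last bit changed. Let $\sigma_u=1$ if the last
bit of $u$ is $0$, and $\sigma_u=-1$ otherwise. Thus
$\sigma_{\bar u}=-\sigma_u$. For each $i$, the sets $I_{\bar u}$ with
$u\in P(i)$ are pairwise disjoint and have union $[n]\setminus\{i\}$.

Choose, independently and uniformly, a sign $\zeta\in\{-1,1\}$ and a shift
$\xi_u\in\{0,\dots,R-1\}$ for each word $u$. For $A\subseteq[n]$ define
\[
 r_u(A)=\bigl(|A\cap I_u|+\xi_u\bigr)\bmod R\ \in\{0,\dots,R-1\},
 \qquad
 a_i(A)=\sum_{u\in P(i)}\sigma_u\,r_{\bar u}(A).
\]
The sum is taken in the integers. For fixed $A$, the variables $r_u(A)$ are
independent and uniform. So the distribution of $a_i(A)$ does not depend on
$A$. Fix a most likely value $\tau_i$ of this distribution, and let $q_i$ be
its probability.

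The \emph{score} of an edge $e=(A,A+i)$ is the integer
\[
 b(e)=\zeta\,(-1)^{|A|}\bigl(a_i(A)-\tau_i\bigr).
\]
Call $e$ a \emph{reset edge} if $r_u(A)=R-1$ for some $u\in P(i)$. Let $G$
consist of
\begin{itemize}
\item all edges of score at least $1$, and
\item all edges of score $0$ that are not reset edges.
\end{itemize}

\subsection{Squares and density}

\begin{lemma}\label{lem:logfree}
The graph $G$ contains no square.
\end{lemma}

\begin{proof}
Suppose that $G$ contains the four edges
\begin{align*}
 e&=(A,A+i), & e'&=(A+j,A+i+j),\\
 f&=(A,A+j), & f'&=(A+i,A+i+j).
\end{align*}
Let $u$ be the shortest word in $P(i)\setminus P(j)$. Then $i\in I_u$ and
$j\in I_{\bar u}$. Put
\[
 D_i=r_u(A+i)-r_u(A),\qquad D_j=r_{\bar u}(A+j)-r_{\bar u}(A).
\]
Each of these is $1$ or $1-R$. Adding $j$ to $A$ changes exactly one term of
$a_i$, and adding $i$ changes exactly one term of $a_j$. Therefore
\[
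 a_i(A+j)-a_i(A)=\sigma_uD_j,\qquad a_j(A+i)-a_j(A)=-\sigma_uD_i .
\]
With $s=-\zeta(-1)^{|A|}\sigma_u\in\{-1,1\}$, this gives
\begin{equation}\label{eq:pairs}
 b(e)+b(e')=sD_j,\qquad b(f)+b(f')=-sD_i .
\end{equation}
All four scores are nonnegative, so $D_i$ and $D_j$ have opposite signs. By
the symmetry between $i$ and $j$, we may assume that $D_i=1$ and $D_j=1-R$.

Then $r_{\bar u}(A)=R-1$. Since $i\notin I_{\bar u}$, also
$r_{\bar u}(A+i)=R-1$. As $\bar u\in P(j)$, both $f$ and $f'$ are reset
edges. They belong to $G$, so $b(f)+b(f')\ge2$. But \eqref{eq:pairs} gives
$|b(f)+b(f')|=1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:logdense}
Each edge of $Q_n$ lies in $G$ with probability at least
$\frac12+\frac1{16}d^{-3/2}$.
\end{lemma}

\begin{proof}
Fix $e=(A,A+i)$. Its score is $0$ with probability $q_i$. Because of the
random sign $\zeta$, the score is positive with probability $(1-q_i)/2$.
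The score depends only on $\zeta$ and the shifts $\xi_{\bar u}$ with
$u\in P(i)$. Whether $e$ is a reset edge depends only on the shifts $\xi_u$
with $u\in P(i)$. These two sets of variables are disjoint, and
$(1-1/R)^d\ge1-d/R=\frac34$. Hence
\begin{equation}\label{eq:keep}
 \PP(e\in G)=\frac{1-q_i}2+q_i\Bigl(1-\frac1R\Bigr)^d\ge\frac12+\frac{q_i}4 .
\end{equation}

To bound $q_i$, let $X=a_i(A)+U$, where $U$ is independent and uniform on
$[-\frac12,\frac12]$. Then
\[
 \operatorname{Var}X=\frac{d(R^2-1)+1}{12}\le\frac{dR^2}{12}.
\]
The density of $X$ is at most $q_i$, so $\PP(|X-\E X|>x)\ge1-2q_ix$ for
$x\ge0$. It follows that
\[
 \operatorname{Var}X\ge\int_0^{1/(2q_i)}2x(1-2q_ix)\,dx=\frac1{12q_i^2}.
\]
Thus $q_i\ge1/(R\sqrt d)=\frac14d^{-3/2}$, and \eqref{eq:keep} gives the
claim.
\end{proof}

Lemmas~\ref{lem:logfree} and~\ref{lem:logdense} prove Theorem~\ref{thm:log}.

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}

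We start from the graph whose edge layers are alternately full and empty.
We map a small part of $Q_n$ to the fixed cube $Q_M$, and on that part we
replace the alternating pattern by the pullback of a dense $C_4$-free
subgraph of $Q_M$. The pullback takes care of the squares that map onto
squares of $Q_M$. The map is designed so that all other new squares can be
destroyed by deleting a further set of edges, whose size is only $O(1/T)$
times that of the modified part.

Fix $n$, and let $T$, $M=T^7$ and $\delta$ be as in the theorem. Put
\[
 N=T^3,\qquad p=T^{-2},\qquad \theta=1-p,\qquad
 \nu_t=N\theta^{N+t},\qquad \lambda_t=\nu_t-\nu_{t+1}=p\nu_t .
\]
Since $\theta^N\le e^{-T}$ and $T\ge16$, for $t\ge0$ we have
\begin{equation}\label{eq:basic}
 \lambda_t\le Te^{-T}\le\frac1{1000\,T},\qquad
 \ln\frac1\theta=\ln\Bigl(1+\frac1{T^2-1}\Bigr)\le\frac1{T^2-1}.
\end{equation}

Let $F$ be the image of an extremal $C_4$-free subgraph of $Q_M$ under a
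uniformly random automorphism of $Q_M$. The cube is edge-transitive, so each
edge of $Q_M$ lies in $F$ with probability $\rho_M$.

\subsection{Markings}\label{sec:markings}
Let $\ell$ be an integer. A \emph{marking at height $\ell$} is the following
random finite set of distinct objects, called \emph{marks}. Each mark has a
\emph{support} $X\subseteq[n]$ and a \emph{colour} $c\in[M]$. The number of
marks with support $X$ and colour $c$ is Poisson with mean
\[
 \frac{\nu_0\,\theta^{-\ell}}{M}\;\theta^{|X|}p^{\,n-|X|}.
\]
These numbers are independent of each other and of $F$.

For $A\subseteq[n]$, let $S(A)$ be the set of marks whose support contains
$A$. Let $\varphi(A)\subseteq[M]$ be the set of their colours, regarded as a
vertex of $Q_M$. By definition,
\begin{equation}\label{eq:meet}
 S(A\cup A')=S(A)\cap S(A').
\end{equation}
In particular, $S(A)$ shrinks as $A$ grows.

Suppose that $|A|=\ell+t$ with $0\le t\le T$. Since
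$\sum_{X\supseteq A}\theta^{|X|}p^{n-|X|}=\theta^{|A|}$, the number $|S(A)|$
is Poisson with mean $\nu_t$. Call $A$ \emph{tight} if $|S(A)|=N-t$. For an
edge $e=(A,A+i)$, the numbers
\[
 Y=|S(A+i)|,\qquad Z=|S(A)\setminus S(A+i)|
\]
are independent Poisson variables with means $\nu_{t+1}$ and $\lambda_t$.
Call $e$
\begin{itemize}
\item \emph{single} if $Y=N-t-1$ and $Z=1$;
\item \emph{null} if $Y=N-t$ and $Z=0$;
\item \emph{multiple} if $Y=N-t-1$ and $Z\ge2$.
\end{itemize}
Call $e$ \emph{active} if it is single, the marks in $S(A)$ have distinct
colours, and the resulting edge $(\varphi(A+i),\varphi(A))$ of $Q_M$ belongs
to $F$. Call $e$ \emph{blocked} if it is single, null or multiple, but is not
active. An edge that has none of the three types is neither active nor
blocked. If $t\le T-1$, both endpoints of an active edge are tight.

The following probabilities depend on $t$ but not on $n$, $\ell$ or the
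edge:
\begin{align*}
 v_t&=\PP(A\text{ is tight}), & w_t&=\PP(e\text{ is single}),\\
 \alpha_t&=\PP(e\text{ is active}), & \beta_t&=\PP(e\text{ is blocked}).
\end{align*}
Explicitly,
\begin{equation}\label{eq:vw}
 v_t=e^{-\nu_t}\frac{\nu_t^{N-t}}{(N-t)!},\qquad
 w_t=e^{-\nu_t}\frac{\lambda_t\,\nu_{t+1}^{N-t-1}}{(N-t-1)!}
    =v_t\,(N-t)\,p\,\theta^{N-t-1}.
\end{equation}
Put $W=\sum_{t=0}^Tw_t$. Sums over even or odd $t$ will always range over
$0\le t\le T$.

\begin{lemma}\label{lem:flat}
We have $0<w_0\le w_1\le\dots\le w_T\le3w_0$. Moreover, $v_t\le e^Tw_0$ for
$0\le t\le T$.
\end{lemma}

\begin{proof}
For $0\le t\le T-1$, formula \eqref{eq:vw} gives
\[
 \frac{w_{t+1}}{w_t}
 =e^{\lambda_t}\,\frac{(N-t-1)\,\theta^{N-t-1}}{\nu_{t+1}}
 =e^{\lambda_t}\Bigl(1-\frac{t+1}N\Bigr)\theta^{-2t-2}.
\]
This is at least $1$, since $1-(t+1)/N\ge1-T/N=\theta$. Multiplying these
ratios and using \eqref{eq:basic}, we get
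\[
 \ln\frac{w_T}{w_0}\le\frac1{1000}+\frac{T(T+1)}{T^2-1}
 \le\frac1{1000}+\frac{16}{15}<\ln3 .
\]
Finally, $(N-t)p\ge T-1\ge15$ and
$\theta^{-N}\le\exp\bigl(T^3/(T^2-1)\bigr)\le e^{T+1}$. So \eqref{eq:vw}
gives $v_t\le3w_0e^{T+1}/15\le e^Tw_0$.
\end{proof}

We will add active edges when $t$ is odd and delete blocked edges when $t$
is even. The next lemma says that this gains edges.

\begin{lemma}\label{lem:gain}
We have
$\displaystyle\sum_{t\text{ odd}}\alpha_t-\sum_{t\text{ even}}\beta_t\ge\delta W$.
\end{lemma}

\begin{proof}
Given that $e$ is single, the $N-t$ marks in $S(A)$ have independent uniform
colours. These are distinct with probability at least
$1-\binom N2/M\ge1-\frac1{2T}$. Since $F$ is independent of the marking,
\begin{equation}\label{eq:alpha}
 \alpha_t\ge\Bigl(1-\frac1{2T}\Bigr)\rho_M\,w_t
 \ge\Bigl(\rho_M-\frac1{2T}\Bigr)w_t .
\end{equation}
The Poisson probabilities give
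\begin{align*}
 \frac{\PP(e\text{ is null})}{w_t}
 &=\frac{\nu_{t+1}}{(N-t)\lambda_t}=\frac{T^2-1}{T^3-t}\le\frac1T,\\
 \frac{\PP(e\text{ is multiple})}{w_t}
 &=\frac{e^{\lambda_t}-1-\lambda_t}{\lambda_t}\le\lambda_t\le\frac1{2T}.
\end{align*}
An edge is active or blocked exactly when it is single, null or multiple.
Therefore
\begin{equation}\label{eq:alphabeta}
 \alpha_t+\beta_t\le\Bigl(1+\frac3{2T}\Bigr)w_t .
\end{equation}

By Lemma~\ref{lem:flat}, $w_t\le w_{t+1}$ for each even $t<T$, and
$w_T\le3w_0\le3W/T$. Thus
$\sum_{t\text{ even}}w_t\le\sum_{t\text{ odd}}w_t+3W/T$, that is,
\[
 \sum_{t\text{ even}}w_t\le\Bigl(1+\frac3T\Bigr)\frac W2 .
\]
Combining this with \eqref{eq:alpha}, \eqref{eq:alphabeta} and
$(1+\frac3{2T})(1+\frac3T)\le1+\frac5T$, we obtain
\begin{align*}
 \sum_{t\text{ odd}}\alpha_t-\sum_{t\text{ even}}\beta_t
 &=\sum_{t=0}^T\alpha_t-\sum_{t\text{ even}}(\alpha_t+\beta_t)\\
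 &\ge\Bigl(\rho_M-\frac1{2T}\Bigr)W-\Bigl(\frac12+\frac5{2T}\Bigr)W
 =\delta W.\qedhere
\end{align*}
\end{proof}

\subsection{The graph}
Put
\[
 J=\Bigl\lceil\frac{\delta e^{-T}}{4w_0}\Bigr\rceil .
\]
We use $J$ markings at each height. This only improves the constant: $J=1$
would already give a positive excess independent of $n$.

Choose $h$ uniformly from $\{0,\dots,T+1\}$, independently of $F$. For every
edge $(A,A+i)$ of $Q_n$ there is a unique way to write
\[
 |A|=\ell+t,\qquad \ell\equiv h\pmod{T+2},\qquad 0\le t\le T+1 .
\]
Call $\ell$ the \emph{height} of the edge and $t$ its \emph{index}. For each
height $\ell$ that occurs, take $J$ markings at height $\ell$, all markings
being independent. Whether an edge belongs to $G\subseteq Q_n$ is decided
from the $J$ markings at its height, as follows.
\begin{enumerate}
\item[(a)] An edge of even index belongs to $G$ if and only if it is not
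blocked in any of the $J$ markings.
\item[(b)] An edge of odd index $t\le T-1$ belongs to $G$ if and only if it
is active in one of the $J$ markings and neither of its endpoints is tight
in any of the other $J-1$.
\item[(c)] No edge of index $T+1$ belongs to $G$.
\end{enumerate}

\begin{lemma}\label{lem:free}
The graph $G$ contains no square.
\end{lemma}

\begin{proof}
Suppose that $G$ contains a square with bottom vertex $B$, middle vertices
$A,A'$, and top vertex $C=A\cup A'$. By (c), none of its edges has index
$T+1$. So all four edges have the same height. The lower edges $(B,A)$ and
$(B,A')$ have some index $t$ with $0\le t\le T-1$, and the upper edges
$(A,C)$ and $(A',C)$ have index $t+1$.

The two edges of odd index share an endpoint. That endpoint is tight in any
marking in which one of them is active. By (b), the two edges are therefore
active in the same marking. From now on we work in this marking. By (a),
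neither edge of even index is blocked in it. We claim that both edges of
even index are active.

\emph{Case 1: $t$ is odd.} The lower edges are active. So $|S(B)|=N-t$, and
there are marks $m,m'\in S(B)$ with
\[
 S(A)=S(B)\setminus\{m\},\qquad S(A')=S(B)\setminus\{m'\}.
\]
By \eqref{eq:meet}, $S(C)=S(B)\setminus\{m,m'\}$. If $m=m'$, then
$S(C)=S(A)$ has size $N-(t+1)$. The edge $(A,C)$ is then null, hence
blocked, which is impossible. So $m\ne m'$, and both upper edges are single.
They are not blocked, so they are active.

\emph{Case 2: $t$ is even.} The upper edges are active. So $|S(C)|=N-t-2$,
and there are marks $m,m'\notin S(C)$ with
\[
 S(A)=S(C)\cup\{m\},\qquad S(A')=S(C)\cup\{m'\}.
\]
By \eqref{eq:meet}, $m\ne m'$. The set $S(B)$ contains $S(A)\cup S(A')$, so
it strictly contains each of $S(A)$ and $S(A')$. Both of these have size
$N-t-1$. Hence each lower edge is single or multiple. They are not blocked,
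so they are active.

In both cases all four edges are active. Thus the marks in $S(B)$ have
distinct colours, and the sets $S(B),S(A),S(C),S(A')$ are four distinct
subsets of $S(B)$. So $\varphi(B),\varphi(A),\varphi(C),\varphi(A')$ are
four distinct vertices of $Q_M$. In this order they form a four-cycle in
$F$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dense}
Each edge of $Q_n$ lies in $G$ with probability at least
$\frac12+\frac19\delta^2e^{-T}$.
\end{lemma}

\begin{proof}
Fix an edge. Its index is uniform on $\{0,\dots,T+1\}$. Let $g_t$ be the
probability that the edge belongs to $G$, given that its index is $t$.

If $t$ is even, the union bound gives $g_t\ge1-J\beta_t$.

Now let $t\le T-1$ be odd, and fix one of the $J$ markings. By
Lemma~\ref{lem:flat} and the choice of $J$, the probability that some
endpoint of the edge is tight in one of the other markings is at most
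\[
 (J-1)(v_t+v_{t+1})\le2(J-1)e^Tw_0\le\frac\delta2 .
\]
This event is independent of $F$ and of the fixed marking. So the fixed
marking satisfies the condition in (b) with probability at least
$\alpha_t(1-\delta/2)$. At most one marking can satisfy that condition,
because an active edge has tight endpoints. As $\alpha_t\le w_t$, we get
\[
 g_t\ge J\alpha_t\Bigl(1-\frac\delta2\Bigr)
 \ge J\Bigl(\alpha_t-\frac\delta2\,w_t\Bigr).
\]

There are $(T+2)/2$ even indices. Lemma~\ref{lem:gain} now gives
\[
 \sum_{t=0}^{T+1}g_t
 \ge\frac{T+2}2+J\Bigl(\delta W-\frac\delta2W\Bigr)
 =\frac{T+2}2+\frac{J\delta W}2 .
\]
We have $W\ge(T+1)w_0$ and $Jw_0\ge\delta e^{-T}/4$. Dividing by $T+2$, the
edge belongs to $G$ with probability at least
\[
 \frac12+\frac{T+1}{T+2}\cdot\frac{\delta^2e^{-T}}8
 \ge\frac12+\frac{\delta^2e^{-T}}9 .\qedhere
\]
\end{proof}

Lemmas~\ref{lem:free} and~\ref{lem:dense} prove Theorem~\ref{thm:transfer},
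and with it Theorem~\ref{thm:main}. Together with the upper bound of
\cite{Zhou}, we now have
\[
 \frac12+10^{-30000}\le\pi_\square(C_4)<0.59088405 .
\]
The exact value of $\pi_\square(C_4)$ remains open.

\end{document}
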